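\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{defi}[thrm]{Definition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{coro}[thrm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathfrak W}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The Wiener Criterion for Fully Nonlinear Equations]{The Wiener Criterion at $\infty$ and at Finite Points for Fully Nonlinear Elliptic and Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a necessary and sufficient Wiener criterion, at $\infty$ and at finite boundary points of arbitrary open sets, for fully nonlinear uniformly elliptic and parabolic equations. The operator need not be convex, concave or homogeneous. For Bellman operators, including Pucci's, the criterion at $\infty$ decides whether the Dirichlet problem with bounded data needs a condition at infinity. It also identifies the domains in which bounded solutions are unique for all linear nondivergence equations with given ellipticity constants.
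\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

Let $\Omega$ be an arbitrary open set and let $f$ be bounded. We study the Dirichlet problem
\begin{equation}\tag{DP}
\LL u=0\quad\text{in }\Omega,\qquad u=f\quad\text{on }\partial\Omega,
\end{equation}
in the viscosity sense. Two cases are treated together:
\[
\begin{array}{lll}
\text{elliptic:}& \LL u=F(x,Du,D^2u), & z=x\in\R^n,\ n\ge2,\\[3pt]
\text{parabolic:}& \LL u=F(x,t,D^2u)-\partial_tu,\quad & z=(x,t)\in\R^{n+1},\ n\ge 1.
\end{array}
\]
The function $F$ has the form
\begin{equation}\label{isaacs}
F(z,p,M)=\inf_\beta\sup_\alpha\big\{\tr(A^{\alpha\beta}(z)M)+d^{\alpha\beta}(z)\cdot p+g^{\alpha\beta}\big\},
\end{equation}
or the same form with $\sup\inf$. The $g^{\alpha\beta}$ are constants such that $F(z,0,0)=0$. The symmetric matrices $A^{\alpha\beta}$ and the vectors $d^{\alpha\beta}$ are locally Lipschitz, uniformly in $\alpha,\beta$, and satisfy
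\[
\lambda I\le A^{\alpha\beta}\le\Lambda I,\qquad |d^{\alpha\beta}|\le\frac{\Lambda_0}{1+|x|},
\]
where $0<\lambda\le\Lambda$. In the parabolic case $d^{\alpha\beta}=0$. No regularity of the coefficients is required at $\infty$.

Every uniformly elliptic $F(D^2u)$ with $F(0)=0$ is of this form. After division by the weight, so is $\operatorname{div}((1+|x|^2)^{\gamma/2}Du)$ for every $\gamma\in\R$. The class is preserved by passing to the dual operator $\widetilde\LL u:=-\LL(-u)$. We call $\LL$ a \emph{Bellman operator} if $F=\sup_\alpha\{\tr(A^\alpha M)+d^\alpha\cdot p\}$. The main example is Pucci's operator $\MM^+(M)=\sup_{\lambda I\le A\le\Lambda I}\tr(AM)$.

\medskip

If $\Omega$ is unbounded, we add $\infty$ to its boundary and assign a value $f(\infty)$. An \emph{upper function} for $f$ is a bounded lower semicontinuous supersolution in $\Omega$ whose lower limit is at least $f$ at every boundary point. The infimum of all upper functions is the upper Perron solution $\overline\HH_f$. The lower Perron solution $\underline\HH_f$ is defined symmetrically. By the comparison principle, $\underline\HH_f\le\overline\HH_f$.

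\begin{defi}
For unbounded $\Omega$, the point $\infty$ is regular if $\overline\HH_{a\mathbf 1_\infty}=\underline\HH_{a\mathbf 1_\infty}=0$ for all $a\in\R$. For bounded $\Omega$, a point $z_0\in\partial\Omega$ is regular if $\overline\HH_f$ and $\underline\HH_f$ tend to $f(z_0)$ at $z_0$ for every $f\in C(\partial\Omega)$.
\end{defi}

The first notion is Abdulla's \cite{A07,A08}: for linear equations it says that the harmonic measure of $\infty$ is null. Abdulla and Brazke \cite{AB} characterised it by a Wiener integral for linear equations in divergence form with weight $|x|^\gamma$, $\gamma>2-n$. We ask whether such a test exists when there is no superposition principle, no energy and no Green function. We ask the same at finite boundary points, which we place at the origin.

\medskip

To define the capacity, let $D_r=B_r$ in the elliptic case and $D_r=B_r\times(-r^2,r^2)$ in the parabolic case. Let $K\subset D_r$ be compact and $a>0$. A function $w$ is \emph{admissible} if it is an upper semicontinuous subsolution in $D_r$, satisfies $0\le w\le a$, and vanishes in a neighbourhood of $K$. We set
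\[
\EE^a[K,D_r]:=\sup\{w: w\text{ admissible}\}.
\]
Thus $a-\EE^a$ is the capacitary potential of $K$ at height $a$. With $E:=\Omega^c$, the capacities are
\begin{align*}
c^a(r)&:=a-\max_{|x|=3r/2}\EE^a[E\cap\overline B_r,B_{2r}](x)&&\text{(elliptic)},\\
c^a(s,r)&:=a-\EE^a[E\cap\overline D_r\cap\{t\le-s^2\},D_{2r}](0,0),\quad 0<s<r&&\text{(parabolic)}.
\end{align*}
For $a<0$, $c^a$ denotes the capacity of $\widetilde\LL$ at height $|a|$. If $F$ is positively homogeneous, then $c^a=|a|c^{\operatorname{sign}a}$. For the Laplacian, $c^1(r)$ is comparable to the usual quotient $\operatorname{cap}(E\cap\overline B_r,B_{2r})/\operatorname{cap}(\overline B_r,B_{2r})$.

In the elliptic case the Wiener sums are
\[
\WW_\infty(a):=\sum_{j\ge1}c^a(2^j),\qquad \WW_0(a):=\sum_{j\ge1}c^a(2^{-j}).
\]
In the parabolic case they are
\[
\WW_\infty(a):=\sum_{j\ge1}c^a(\rho_j^{-1},\rho_{j+2}^{-1}),\qquad \WW_0(a):=\sum_{j\ge1}c^a(\rho_{j+2},\rho_j).
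\]
Here $(\rho_j)$ is any positive sequence with $\rho_{j+1}\le\rho_j/4$ and $\sum_j(\rho_{j+1}/\rho_j)^\kappa<\infty$, where $\kappa=\kappa(n,\lambda,\Lambda)\in(0,1)$ is fixed in the proof. One may take $\rho_j=(j!)^{-2/\kappa}$.

Our main result is the following.

\begin{thrm}\label{main}
Let $\LL$ be elliptic or parabolic as above, and let $\Omega$ be open.
\begin{enumerate}
\item If $\Omega$ is unbounded, then $\infty$ is regular if and only if $\WW_\infty(a)=\infty$ for every $a\ne0$.
\item If $\Omega$ is bounded and $0\in\partial\Omega$, then $0$ is regular if and only if $\WW_0(a)=\infty$ for every $a\ne0$.
\end{enumerate}
\end{thrm}

For Bellman operators a single series suffices, and it settles the uniqueness question of \cite{A07,A08,AB}.

\begin{coro}\label{bellman}
Let $\LL$ be an elliptic or parabolic Bellman operator and let $\Omega$ be unbounded. The following are equivalent.
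\begin{enumerate}
\item $\infty$ is regular.
\item For every bounded $f$, neither $\overline\HH_f$ nor $\underline\HH_f$ depends on $f(\infty)$.
\item $\WW_\infty(1)=\infty$.
\end{enumerate}
If they fail, the functions $\overline\HH_{a\mathbf 1_\infty}$, $a\ge0$, are distinct bounded solutions with zero data on the finite boundary.
\end{coro}

In divergence form, the regularity of $\infty$ is the same for all uniformly elliptic operators \cite{A12}. In nondivergence form the substitute is the following.

\begin{coro}\label{linear}
Let $\Omega\subset\R^n$ be unbounded and satisfy an exterior cone condition at each finite boundary point. The following are equivalent.
\begin{enumerate}
\item For every measurable symmetric $A$ with $\lambda I\le A\le\Lambda I$, the only bounded $u\in W^{2,n}_{\rm loc}(\Omega)\cap C(\overline\Omega)$ with $\tr(AD^2u)=0$ and $u|_{\partial\Omega}=0$ is $u=0$.
\item $\WW_\infty(1)=\infty$ for the operator $\MM^+$.
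\end{enumerate}
\end{coro}

As an illustration, we evaluate the sums for a thorn. For $\lambda=\Lambda$ this is the classical test \cite{IM}.

\begin{coro}\label{thorn}
Let $\LL u=\MM^+(D^2u)$ and suppose $q:=(n-2)\Lambda/\lambda-1>0$. Let $E=\{x_n\ge0,\ |x'|\le\varphi(x_n)\}$, where $\varphi$ is continuous and nondecreasing and $0<\varphi(t)\le t$ for $t>0$. Then $\infty$ is regular for $E^c$, respectively $0$ is regular for $B_1\setminus E$, if and only if
\[
\int\Big(\frac{\varphi(t)}{t}\Big)^q\,\frac{dt}{t}
\]
diverges at $\infty$, respectively at $0$.
\end{coro}

\subsection{Historical remarks}
Wiener's test \cite{Wi} was extended to measurable coefficients in divergence form in \cite{LSW}, and to weights in \cite{FJK}. For equations of $p$-Laplace type, sufficiency is due to Maz'ya \cite{Ma} and necessity for all $p$ to Kilpel\"ainen and Mal\'y \cite{KM}. Labutin \cite{La} obtained the criterion for $k$-Hessian equations. The last two works estimate a supersolution by the Wolff potential of its Riesz measure. The operators \eqref{isaacs} have no such measure in general.

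In nondivergence form, regular points depend on the operator \cite{Mi}, so the capacity must depend on it too. Bauman \cite{Ba} proved a Wiener test for linear equations with continuous coefficients. The closest work to ours is that of Lee and Lee \cite{LL}. For positively homogeneous $F(D^2u)$ they define a capacity through capacitary potentials and prove sufficiency at finite points. They prove necessity under additional hypotheses, which include concavity. Fundamental solutions and Liouville theorems for homogeneous operators are studied in \cite{ASS}.

For the heat equation, criteria were found by Landis \cite{Lan} and by Evans and Gariepy \cite{EG}. Our parabolic sums use Landis's idea of time blocks whose scales separate faster than geometrically; see also \cite{TU}. Jung, Kim and Lee \cite{JKL} give sufficient conditions and necessary conditions for linear equations with two-sided Gaussian bounds. Avelin and Parviainen \cite{AP} characterise regularity for the $p$-parabolic equation. The requirement of divergence at every height already appears in their work.

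At $\infty$, the tests in \cite{A07,A08,A12,AB} concern linear equations, and \cite{Hao} treats the $p$-Laplacian on graphs. We know of no earlier necessary and sufficient test for general fully nonlinear operators, or even for Pucci's operators with $n\ge3$ and $\lambda<\Lambda$.

The sufficiency in Theorem \ref{main} follows from the classical iteration. The new part is necessity. The linear proof adds the potentials of the dyadic pieces of $E$, but a sum of supersolutions need not be a supersolution here. Instead, at each scale we approximate the solution by a member of a one-parameter family of local solutions that vanish on the same set. The parameter is then improved by a variant of De Giorgi's oscillation lemma (Lemma \ref{key}).

We note two limitations. Divergence form equations with merely measurable coefficients are not of the form \eqref{isaacs}. Also, beyond Bellman operators and their duals, we do not characterise the independence of $\overline\HH_f$ from $f(\infty)$ for all bounded $f$.

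\subsection{Notation}
Constants $C$ depend only on $n,\lambda,\Lambda,\Lambda_0$ unless indicated otherwise. In the parabolic case $\partial D_r$ means the parabolic boundary. We put
\[
\begin{array}{lll}
D_r^-=B_r,& A_r=\{r/8<|x|<r/2\}&\text{(elliptic)},\\[3pt]
D_r^-=B_r\times(-r^2,0],\quad& A_r=D^-_{r/2}&\text{(parabolic)}.
\end{array}
\]
With $\varepsilon>0$ the weak Harnack exponent from (P4) below, let
\[
\av{g}{r}:=\Big(\frac1{|A_r|}\int_{A_r}|g|^\varepsilon\Big)^{1/\varepsilon}.
\]
Finally, we abbreviate $\EE_R^a:=\EE^a[E\cap\overline D_R,D_{2R}]$.

\section{Preliminaries}

Let $\MM^-(M)=-\MM^+(-M)$. Define $\PP^\pm u=\MM^\pm(D^2u)\pm\Lambda_0|Du|/(1+|x|)$ in the elliptic case, and $\PP^\pm u=\MM^\pm(D^2u)-\partial_tu$ in the parabolic case. An \emph{extremal subsolution} satisfies $\PP^+u\ge0$, and an \emph{extremal supersolution} satisfies $\PP^-u\le0$. Extremal subsolutions obey the maximum principle in bounded open sets. They are closed under finite maxima and under adding constants.

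We use the following standard facts. See \cite{CIL} for (P1) and for existence. See \cite{CC,Tr} for the elliptic estimates and \cite{Wa,IS} for the parabolic ones.

\begin{itemize}
\item[(P1)] Let $V\ge0$ be Lipschitz. If $\LL u\ge Vu$ and $\LL v\le Vv$, with $u$ upper and $v$ lower semicontinuous, then $\PP^+(u-v)\ge V(u-v)$. In particular the comparison principle holds in bounded open sets. If $\LL$ is a Bellman operator and $V=0$, then $u-v$ is a subsolution, and the sum of two supersolutions is a supersolution.

\item[(P2)] The equation $\LL h=Vh$ in $D_r$ has a unique continuous solution with given constant values on $\partial D_r$. Where $V=0$, bounded solutions satisfy the Krylov--Safonov H\"older estimates, in the interior and up to $\partial D_r$. We take $\kappa$ no larger than the interior exponent.

\item[(P3)] If $w\ge0$ is a continuous extremal subsolution in $D_r^-$, then
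\[
\sup_{D^-_{r/4}}w\le C\av wr.
\]

\item[(P4)] Let $u\ge0$ be an extremal supersolution in $D_{2r}$. In the elliptic case,
\[
\av us\le C(r/s)\min_{|x|=3r/2}u\qquad\text{for }0<s\le r,
\]
where $C(r/s)$ is bounded for bounded $r/s$. In the parabolic case, for $0<s\le r$ and $0<\sigma<1/4$,
\[
\Big(s^{-n-2}\int_{A_s\cap\{t<-\sigma s^2\}}u^\varepsilon\Big)^{1/\varepsilon}\le C_\sigma\,u(0,0).
\]

\item[(P5)] There is $\theta_0<1$ such that the following holds. If $w\le1$ is a continuous extremal subsolution in $D_r^-$ and $w\le0$ on at least half of $A_r$, then $w\le\theta_0$ in $D^-_{r/4}$.
\end{itemize}

Fact (P3) is the local maximum principle, which holds for every positive exponent. Fact (P4) is the weak Harnack inequality, and (P5) is that inequality applied to $1-w^+$. In the elliptic case these estimates are applied on annuli, where the rescaled drift is bounded. The maximum principle then carries a bound from the sphere $|x|=r/4$ into the ball. In the parabolic case of (P5), at least one eighth of $A_r$ lies in $\{w\le0\}\cap\{t<-3r^2/32\}$, which gives the required time gap.

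In the parabolic case (P4) omits a thin slice at the top of $A_s$. Bounding $\min\{u,\eta\}$ by $\eta$ on that slice gives, for all $\eta,\sigma>0$ and with a new $C_\sigma$,
\begin{equation}\label{trunc}
\av{\min\{u,\eta\}}s\le\sigma\eta+C_\sigma\,u(0,0).
\end{equation}

\subsection{Preliminaries in Potential Theory}
To avoid irregular boundary points in the estimates, we replace obstacles by absorption terms. This is a classical device; see \cite{DM}.

\begin{lemma}\label{abs}
Let $V\ge0$ be Lipschitz and $b>0$. For $0\le a\le b$ let $h^a$ solve $\LL h^a=Vh^a$ in $D_r$ with $h^a=a$ on $\partial D_r$. Put $u=b-h^b$.
\begin{enumerate}
\item We have $0\le a-h^a\le u$ and $|h^a-h^{a'}|\le|a-a'|$, and $0\le h^a\le a$.
\item The function $u$ is a nonnegative extremal supersolution.
\item If $v,v'$ are continuous solutions of $\LL v=Vv$ in an open set, then $(v-v')^+$ and $|v-v'|$ are extremal subsolutions there.
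\item Every subsolution $0\le w\le a$ of $\LL$ in $D_r$ that vanishes on $\{V>0\}$ satisfies $w\le h^a$.
\item If $V$ is replaced by $\mu V$ and $\mu\uparrow\infty$, then $h^a$ decreases to a subsolution of $\LL$ that vanishes on $\{V>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a'\le a$, the function $h^{a'}+a-a'$ is a supersolution of $\LL h=Vh$. Hence $0\le h^a-h^{a'}\le a-a'$. Since $h^0=0$, this gives (1). Part (2) follows from $\PP^+h^b\ge Vh^b\ge0$, and (3) follows from (P1). In (4) we have $\LL w\ge0=Vw$, so the comparison principle applies.

In (5), monotonicity follows by comparison. A decreasing limit of continuous subsolutions is an upper semicontinuous subsolution. Suppose $V(z_0)>0$, and choose a Euclidean ball of radius $s$ about $z_0$ on whose closure $V>0$. For a suitable $C'$ independent of $\mu$, the function $a|z-z_0|^2/s^2+C'/\mu$ is a supersolution of $\LL h=\mu Vh$ in this ball. Thus $h^a(z_0)\le C'/\mu$.
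\end{proof}

\begin{lemma}\label{pot}
The function $\EE^a[K,D_r]$ vanishes on $K$. It is a continuous solution in $D_r\setminus K$ and takes the value $a$ on $\partial D_r$. Moreover $a-\EE^a[K,D_r]$ is nondecreasing in $a$, and hence so are the capacities $c^a$ for $a>0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{abs} with $V=\mu(\delta-\dist(\cdot,K))^+$. By (4) and (5), $\EE^a$ is obtained from $h^a$ by letting first $\mu\to\infty$ and then $\delta\to0$. The assertions follow from (P2), the stability of viscosity solutions and Lemma \ref{abs}(1).
\end{proof}

\subsection{Potentials and Perron solutions}

\begin{lemma}\label{perron}
Let $a,R>0$.
\begin{enumerate}
\item If $R'\ge R$, then $\EE^a_{R'}\le\EE^a_R$ in $D_{2R}$.
\item The function $\EE^a_R$, extended by $a$ outside $\overline D_{2R}$, is a supersolution in $\Omega$.
\item If $U\ge0$ is a supersolution in $\Omega$ and $U\ge a$ in $\Omega\setminus D_R$, then $U\ge\EE_R^a$ in $\Omega\cap D_{2R}$.
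\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by restricting admissible functions. For (2), note that $\EE^a_R\le a$ with equality on $\partial D_{2R}$, and that constants are solutions. In the parabolic case we take the value from below on the top face; an upward jump in time preserves supersolutions.

For (3), let $w$ be admissible and consider a boundary point of $\Omega\cap D_{2R}$. If it lies in $\overline D_R$, then it belongs to $E$, and $w=0\le U$ near it. Otherwise $w\le a\le U$ near it. The comparison principle gives $w\le U$.
\end{proof}

\section{Proof of the Main Theorem}

The theorem follows from two estimates over a finite range of scales $r_0>r_1>\cdots$. In the elliptic case we take
\[
r_j=2^{-j}r_0,\qquad K_j=E\cap\overline B_{r_j},\qquad c_j^a=c^a(r_j),\qquad e_j=0.
\]
In the parabolic case we assume $r_{j+1}\le r_j/4$ and take
\[
K_j=E\cap\overline D_{r_j}\cap\{t\le-r_{j+2}^2\},\qquad c_j^a=c^a(r_{j+2},r_j),\qquad e_j=(r_{j+1}/r_j)^\kappa.
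\]
The first estimate gives sufficiency.

\begin{prop}\label{upper}
Let $b,\eta>0$. If $\EE^b_{r_0}>\eta$ at some point of $D_{2r_{m+3}}$, then
\[
\sum_{j=0}^m c_j^\eta\le Cb\Big(1+\sum_{j=0}^{m+2}e_j\Big).
\]
\end{prop}

\begin{proof}
Choose an admissible $w$ that exceeds $\eta$ at that point, and put $M_j=\sup_{D_{2r_j}}w$. Then $\eta<M_j\le b$ for $j\le m+3$. For $j\le m$ the restriction of $w$ to $D_{2r_j}$ is admissible at height $M_j$, so
\[
w\le\EE^{M_j}[K_j,D_{2r_j}].
\]
Also $c_j^{M_j}\ge c_j^\eta$ by Lemma \ref{pot}.

In the elliptic case it follows that $w\le M_j-c_j^\eta$ on $|x|=3r_j/2$. The maximum principle gives $M_{j+1}\le M_j-c_j^\eta$.

In the parabolic case $\EE^{M_j}[K_j,D_{2r_j}]$ is a solution in $D_{r_{j+2}}$. The H\"older estimate gives $M_{j+3}\le M_j-c_j^\eta+Cb\,e_{j+2}$.

In both cases the claim follows by summing over $j\le m$.
\end{proof}

The next lemma replaces superposition. It reduces the distance from $v$ to a one-parameter family of functions, with an error linear in the potential $u$.

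\begin{lemma}\label{key}
There is $\theta<1$ with the following property. Let $v$, $u$ and $h^a$, $0\le a\le b$, be continuous in $D_r^-$, with $0\le v\le b$. Assume that for all $a,a'\in[0,b]$:
\begin{enumerate}
\item $(v-h^a)^+$ and $(h^a-v)^+$ are extremal subsolutions;
\item $0\le a-h^a\le u$ and $|h^a-h^{a'}|\le|a-a'|$.
\end{enumerate}
If $|v-h^a|\le\eta$ in $D_r^-$ for some $a\in[0,b]$, then there is $a'\in[0,b]$ with $|a'-a|\le\eta$ and
\[
|v-h^{a'}|\le\theta\eta+C\av{\min\{u,\eta\}}{r/4}\qquad\text{in }D^-_{r/16}.
\]
\end{lemma}

\begin{proof}
Put $w=v-h^a$. One of $w^+$, $w^-$ vanishes on at least half of $A_r$. By (P5), the values of $w$ in $D^-_{r/4}$ lie in $[-\eta,\theta_0\eta]$ or in $[-\theta_0\eta,\eta]$. Let $\ell$ be the midpoint of this interval and $\theta=(1+\theta_0)/2$. Then $|\ell|\le\eta$, and by (2),
\[
|v-(a+\ell)|\le|w-\ell|+(a-h^a)\le\theta\eta+u\qquad\text{in }D^-_{r/4}.
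\]
Let $a'$ be the point of $[0,b]$ nearest to $a+\ell$. Then $|a'-a|\le\eta$. Since $v$ takes values in $[0,b]$, we also have $|v-a'|\le\theta\eta+u$. Using (2) again, we get two bounds in $D^-_{r/4}$:
\[
|v-h^{a'}|\le\theta\eta+2u,\qquad |v-h^{a'}|\le|w|+|a-a'|\le2\eta.
\]
Therefore $(|v-h^{a'}|-\theta\eta)^+\le2\min\{u,\eta\}$ in $D^-_{r/4}$. By (1), the left side is an extremal subsolution. Apply (P3) to it with $r/4$ in place of $r$.
\end{proof}

The second estimate gives necessity. Define
\[
\begin{array}{ll}
S_m=\{r_m/16<|x|<r_m/4\}&\text{(elliptic)},\\[3pt]
S_m=B_{2r_{m+2}}\times(-4r_{m+2}^2,-r_{m+2}^2)\quad&\text{(parabolic)}.
\end{array}
\]

\begin{prop}\label{lower}
Let $b>0$ and $m\ge0$. In the elliptic case assume that $m$ is a multiple of $4$. Then
\[
\EE^b_{r_0}\ge b-C\sum_{j=0}^m\big(c_j^b+b\,e_j\big)
\]
on a subset of $S_m$ of measure at least $|S_m|/2$.
\end{prop}

\begin{proof}
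\emph{Step 1: Approximation.} For small $\delta>0$ and for $\mu>0$, put
\[
V=\mu(\delta-\dist(\cdot,E))^+,\qquad \zeta_j=(1-\dist(\cdot,D_{r_j})/\delta)^+.
\]
In the elliptic case let $\chi_j=1$. In the parabolic case let $\chi_j(t)\in[0,1]$ be Lipschitz, equal to $1$ for $t\le-r_{j+2}^2$ and to $0$ for $t\ge-r_{j+2}^2+\delta$.

Let $v$ solve $\LL v=V\zeta_0v$ in $D_{2r_0}$ with boundary value $b$. For $j\le m$, let $h_j^a$ be the family of Lemma \ref{abs} in $D_{2r_j}$ with absorption $V\zeta_j\chi_j$, and let $u_j=b-h_j^b$. Put
\[
\gamma_j=\min_{|x|=3r_j/2}u_j\quad\text{(elliptic)},\qquad \gamma_j=u_j(0,0)\quad\text{(parabolic)}.
\]
As $\delta\to0$, the support of $V\zeta_j\chi_j$ eventually lies in any given neighbourhood of $K_j$. By Lemma \ref{abs}(4), $\gamma_j\le c_j^b+o(1)$ as $\delta\to0$, uniformly in $\mu$.

By Lemma \ref{abs}(5), $v$ decreases as $\mu\to\infty$ to a function that is admissible for $\EE^b_{r_0}$. A decreasing intersection of subsets of $S_m$ of measure at least $|S_m|/2$ has measure at least $|S_m|/2$. Letting $\mu\to\infty$ and then $\delta\to0$, we see that it suffices to prove
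\begin{equation}\label{goal}
v\ge b-C\sum_{j=0}^m(\gamma_j+b\,e_j)\qquad\text{on at least half of }S_m.
\end{equation}

\emph{Step 2: The elliptic case.} For $j=0,4,\dots,m$ we construct $a_j\in[0,b]$ and $\eta_j\ge0$ such that
\begin{equation}\label{ind}
|v-h_j^{a_j}|\le\eta_j\qquad\text{in }B_{r_j/4}.
\end{equation}
Since $v=h_0^b$, we start with $a_0=b$ and $\eta_0=0$.

Assume \eqref{ind} for some $j<m$. In $B_{r_j}$, the functions $v$ and $h_j^a$ all solve the equation with absorption $V$. By Lemma \ref{abs}, Lemma \ref{key} applies with $r=r_j/4$ and $u=u_j$. Note that $r_j/16=r_{j+4}$. Together with (P4), we obtain $a_{j+4}$ such that $|a_{j+4}-a_j|\le\eta_j$ and
\[
|v-h_j^{a_{j+4}}|\le\theta\eta_j+C\gamma_j\qquad\text{in }B_{r_{j+4}/4}.
\]
Next, for each $a$, the function $|h_j^a-h_{j+4}^a|$ is an extremal subsolution in $B_{r_{j+4}}$. It is bounded by $u_j+u_{j+4}$. By (P3) and (P4), it is at most $C(\gamma_j+\gamma_{j+4})$ in $B_{r_{j+4}/4}$. Hence \eqref{ind} holds for $j+4$ with
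\[
\eta_{j+4}=\theta\eta_j+C(\gamma_j+\gamma_{j+4}).
\]
Summing this recursion gives $\sum\eta_j\le C\sum\gamma_j$. Thus $a_m\ge b-C\sum\gamma_j$.

By \eqref{ind}, $v\ge a_m-u_m-\eta_m$ on $S_m=A_{r_m/2}$. By (P4) and Chebyshev's inequality, $u_m\le C\gamma_m$ on at least half of $S_m$. This proves \eqref{goal}.

\emph{Step 3: The parabolic case, within one block.} Let $v_j$ solve $\LL v_j=V\zeta_0\chi_jv_j$ in $D_{2r_0}$ with boundary value $b$. By uniqueness, $v_j=v$ for $t\le-r_{j+2}^2$. In $D_{r_j}$, the functions $v_j$ and $h_j^a$ all solve the equation with absorption $V\chi_j$. So Lemma \ref{key} applies to them in $D_r^-$ for every $r\le r_j$.

Estimate the last term in that lemma by \eqref{trunc}, with $\sigma$ so small that $\theta_1:=\theta+C\sigma<1$. Each application then replaces $r$ by $r/16$ and $\eta$ by $\theta_1\eta+C\gamma_j$. We fix $\kappa$ so that, in addition to (P2), $16^{-\kappa}\ge\theta_1$.

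Start with $r=r_j$, $a=b$ and $\eta=b$, and stop at the last radius that is at least $2r_{j+1}$. This gives $a_j\in[0,b]$ with
\[
|v_j-h_j^{a_j}|\le C(b\,e_j+\gamma_j)\qquad\text{in }D^-_{2r_{j+1}}.
\]
Since $v_0=h_0^b$, we may take $a_0=b$. It follows that
\begin{equation}\label{block}
|v-a_j|\le C(b\,e_j+\gamma_j)+u_j\qquad\text{in }D^-_{2r_{j+1}}\cap\{t<-r_{j+2}^2\}.
\end{equation}

\emph{Step 4: The parabolic case, matching the blocks.} Let $j<m$. The set $S_j$ lies in the region of \eqref{block} for both $j$ and $j+1$. We have $S_j=A_s\cap\{t<-s^2/16\}$ with $s=4r_{j+2}\le r_{j+1}$. Hence (P4) applies on $S_j$ to both $u_j$ and $u_{j+1}$.

By Chebyshev's inequality, there is a point of $S_j$ at which $u_j\le C\gamma_j$ and $u_{j+1}\le C\gamma_{j+1}$. Evaluating both instances of \eqref{block} at this point gives
\[
|a_{j+1}-a_j|\le C(\gamma_j+\gamma_{j+1}+b\,e_j+b\,e_{j+1}).
\]
Therefore $a_m\ge b-C\sum_{j\le m}(\gamma_j+b\,e_j)$. Finally, $u_m\le C\gamma_m$ on at least half of $S_m$, so \eqref{block} with $j=m$ yields \eqref{goal}.
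\end{proof}

It remains to translate these estimates into statements about Perron solutions. By duality it is enough to relate upper Perron solutions to the sums with $a>0$.

Below, the $r_j$ are consecutive terms, in decreasing order, of the sequence of radii in the relevant Wiener sum. The sums $\sum e_j$ are then bounded. They are arbitrarily small if all the radii used are close to $0$, respectively to $\infty$.

\begin{prop}\label{infinity}
Let $\Omega$ be unbounded. Then $\overline\HH_{b\mathbf 1_\infty}=0$ for all $b>0$ if and only if $\WW_\infty(a)=\infty$ for all $a>0$.
\end{prop}

\begin{proof}
Suppose $\overline\HH_{b\mathbf 1_\infty}(z)>\eta>0$. By Lemma \ref{perron}(2), the extension of $\EE^b_R$ is an upper function for $b\mathbf 1_\infty$. Hence $\EE_R^b(z)>\eta$ for all large $R$. Apply Proposition \ref{upper} with a fixed innermost radius such that $z\in D_{2r_{m+3}}$, and let $r_0\to\infty$. This gives $\WW_\infty(\eta)<\infty$.

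Conversely, suppose $\WW_\infty(a)<\infty$ for some $a>0$. Fix the innermost radius in Proposition \ref{lower} so large that the error term, for $b=a$, is at most $a/2$ for all choices of $r_0$. The set $S=S_m$ is then fixed. Along a sequence $R\to\infty$, we have $\EE_R^a\ge a/2$ on at least half of $S$. By Lemma \ref{perron}(1) these subsets decrease. So there is a point $z\in S$ with $\EE^a_R(z)\ge a/2$ for all large $R$, and necessarily $z\in\Omega$.

Every upper function $U$ for $2a\mathbf 1_\infty$ is nonnegative and satisfies $U\ge a$ in $\Omega\setminus D_R$ for large $R$. Lemma \ref{perron}(3) gives $U(z)\ge a/2$. Hence $\overline\HH_{2a\mathbf 1_\infty}(z)>0$.
\end{proof}

\begin{prop}\label{finite}
Let $\Omega$ be bounded and $0\in\partial\Omega$. Then $\limsup_{z\to0}\overline\HH_f(z)\le f(0)$ for all $f\in C(\partial\Omega)$ if and only if $\WW_0(a)=\infty$ for all $a>0$.
\end{prop}

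\begin{proof}
Suppose that all the sums diverge. Given $f$ and $\tau>0$, choose $r_0$ such that $f\le f(0)+\tau$ on $\partial\Omega\cap\overline D_{2r_0}$, and let $b>\operatorname{osc}f$. By Lemma \ref{perron}(2), $f(0)+\tau+\EE^b_{r_0}$ extends to an upper function for $f$. By Proposition \ref{upper}, $\EE^b_{r_0}(z)\to0$ as $z\to0$. Letting $\tau\to0$ gives the claim.

Conversely, suppose $\WW_0(a)<\infty$. By Proposition \ref{lower}, for small $r_0$ there are points $z_k\in\Omega$ with $z_k\to0$ and $\EE^a_{r_0}(z_k)\ge a/2$. Let
\[
\phi=e^{N|x|^2}-1\quad\text{(elliptic)},\qquad\phi=|x|^2+t^2/N\quad\text{(parabolic)}.
\]
For large $N$ we have $\PP^-\phi\ge0$ in $\Omega$, so every positive multiple of $\phi$ is a subsolution of $\LL$. Choose a multiple $f$ with $f\ge a$ outside $D_{r_0}$.

Every upper function $U$ for $f|_{\partial\Omega}$ satisfies $U\ge f$ in $\Omega$, by comparison. Lemma \ref{perron}(3) then gives $U\ge\EE^a_{r_0}$. Thus $\overline\HH_f(z_k)\ge a/2$, while $f(0)=0$.
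\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Propositions \ref{infinity} and \ref{finite} to $\LL$ and to $\widetilde\LL$. The lower Perron solution of $f$ for $\LL$ is the negative of the upper Perron solution of $-f$ for $\widetilde\LL$. Since $\underline\HH_f\le\overline\HH_f$, both assertions follow.
\end{proof}

\section{Proof of the Corollaries}

For a Bellman operator, every subsolution of $\widetilde\LL$ is a subsolution of $\LL$. Hence $c^{-1}\ge c^1$. By homogeneity, only the height $a=1$ is needed in Theorem \ref{main}. Lemma \ref{perron} and homogeneity also give
\[
\omega:=\overline\HH_{\mathbf 1_\infty}=\lim_{R\to\infty}\EE^1_R .
\]
By (P2), $\omega$ is a solution in $\Omega$.

\begin{proof}[Proof of Corollary \ref{bellman}]
Theorem \ref{main} shows that (1) and (3) are equivalent, and that they hold exactly when $\omega=0$. Taking $f=0$ on the finite boundary shows that (2) implies (1).

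Let $f'=f+a\mathbf 1_\infty$ with $a>0$, and let $W$ be an upper function for $\mathbf 1_\infty$. By (P1), adding $aW$ to an upper function for $f$ gives an upper function for $f'$. Likewise, subtracting $aW$ from a lower function for $f'$ gives a lower function for $f$. Hence
\[
0\le\overline\HH_{f'}-\overline\HH_f\le a\omega,\qquad 0\le\underline\HH_{f'}-\underline\HH_f\le a\omega .
\]
So (1) implies (2). The last assertion follows from $\overline\HH_{a\mathbf 1_\infty}=a\omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
Let $u$ be as in (1). By Bony's maximum principle \cite{Li}, both $u$ and $-u$ are viscosity subsolutions of $\MM^+$. Comparison with upper functions gives $|u|\le\omega\sup|u|$. So (2) implies (1).

If (2) fails, then $\omega\not\equiv0$. By the Evans--Krylov theorem \cite{CC}, $\omega\in C^2(\Omega)$. Hence $\tr(AD^2\omega)=0$ for a measurable $A$ with $\lambda I\le A\le\Lambda I$.

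Let $\xi$ be a finite boundary point. Near $\xi$ we have $\omega\le\EE^1[E\cap\overline B_r(\xi),B_{2r}(\xi)]$. By scale invariance, an exterior cone bounds the capacities at $\xi$ from below at all small scales. Proposition \ref{upper} then gives $\omega(x)\to0$ as $x\to\xi$. So (1) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thorn}]
Since $\varphi$ is monotone, it is enough to prove
\begin{equation}\label{th}
C^{-1}\big(\varphi(r/2)/r\big)^q\le c^1(r)\le C\big(\varphi(r)/r\big)^q.
\end{equation}
A direct computation shows that $v_\rho=(1-(\rho/|x'|)^q)^+$ solves $\MM^+(D^2v_\rho)=0$ where it is positive. The function $v_{2\varphi(r)}$ is admissible in the definition of $c^1(r)$. This gives the upper bound.

For the lower bound, let $K=\{|x'|\le\rho\}\cap\overline B_1$ with $\rho\le1$. Put $h=\EE^1[K,B_2]$, $u=1-h$ and $c=\min_{|x|=3/2}u$. We claim that $c\ge\rho^q/C$.

The function $h$ is continuous, because $K$ is a convex body. In $B_1$, the functions $v_\rho$ and $ah$ vanish on $K$ and are solutions off $K$. So Lemma \ref{key} applies with $h^a=ah$ and $b=1$. We may assume $\varepsilon q<n-1$, since (P3) and (P4) remain valid for smaller $\varepsilon$. Then $\av{1-v_\rho}1\le C\rho^q$, and (P3) and (P4) give
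\[
|v_\rho-h|\le C(\rho^q+c)\qquad\text{in }B_{1/4}.
\]
Apply Lemma \ref{key} $m$ times, and put $s=16^{-m}/4$. We obtain $a\in[0,1]$ with
\[
(1-a)+\sup_{B_s}|v_\rho-ah|\le C\rho^q+C_mc,
\]
where $C$ does not depend on $m$. By (P4), some point of $B_s$ has $u\le C_mc$. If $\rho\le s$, then $1-v_\rho\ge(\rho/s)^q$ at that point, and so
\[
(\rho/s)^q\le C\rho^q+C_mc.
\]
Fix $m$ with $s^{-q}\ge2C$. This proves the claim for $\rho\le s$. For $s<\rho\le1$ it follows by monotonicity in $\rho$.

Finally, let $y=\frac34re_n$. The set $E\cap\overline B_r$ contains $y+\frac r8K$ with $\rho=\min\{1,8\varphi(r/2)/r\}$. Let $w$ be admissible in the definition of $c^1(r)$. Restricting $w$ to $B_{r/4}(y)$ and using the maximum principle gives $1-w\ge c$ in $B_{3r/16}(y)$. The weak Harnack inequality then gives $1-w\ge c/C$ on $|x|=3r/2$. This is the lower bound in \eqref{th}.
\end{proof}

\end{document}
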